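\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Optimal Coalitions in Markov Random Fields,\\ at and away from Criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many voters does it take to control an election when the votes are correlated? Koehler, Lifshitz, Minzer and Mossel showed that $O(n/\log n)$ suffice for monotone rules, if the votes form a bounded-degree Markov random field with bounded marginals and a log-Sobolev inequality.

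We prove that under these assumptions every rule has a coalition of $O(n/\log^2 n)$ voters that can force one of the outcomes. This order is optimal. We then prove the same bound for lattice fields that need not satisfy a log-Sobolev inequality or have a spectral gap. These include the critical planar Ising model with arbitrary external fields, and the low-temperature plus phase in every dimension. In particular, a Gibbs state of the planar Ising model admits sublinear coalitions for all rules if and only if it is extremal.

The proofs use a log-Sobolev inequality that improves by a factor $\log n$ when an adversary may rewrite a small set of sites, and a coupling of boundary conditions that disagrees only on an independent random fractal.
\end{abstract}

\section{Introduction}

Ben-Or and Linial \cite{BL} asked how large a coalition a voting rule can withstand. The coalition is fixed in advance, and its members vote after seeing everyone else. For $n$ independent fair votes, Kahn, Kalai and Linial \cite{KKL} proved that $O(n/\log n)$ voters can control any rule. Ajtai and Linial \cite{AL} found a rule that withstands $cn/\log^2 n$ voters.

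Koehler, Lifshitz, Minzer and Mossel \cite{KLMM} took up the question for correlated votes. They extended the KKL theorem, and with it the bound $O(n/\log n)$, to bounded-degree Markov random fields satisfying a log-Sobolev inequality. They also observed that the conclusion fails for the symmetric low-temperature Ising model. This leaves two questions. What is the right size of a coalition for correlated voters? And is fast mixing really what produces small coalitions, or do they persist at a critical point and inside a pure phase?

We show that the right order is $n/\log^2 n$, and that fast mixing is not needed. For the planar Ising model, the only obstruction is the coexistence of two phases. The proof has three parts.
\begin{itemize}
\item We show that some \emph{set} of voters has influence $\Omega(\log^2 n/n)$ per member, times the variance. For single voters this is false. The extra logarithm comes from a new functional inequality, which we prove by studying its extremizers. No Fourier basis is used.
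\item At a critical point, boundary conditions are felt at all scales. We confine their effect to a small random set that is \emph{independent} of the votes, and can therefore serve as a coalition.
\item Collecting influential sets greedily does not build a coalition, because different sets may push in different directions. We replace the greedy argument by convex duality.
\end{itemize}

\section{Definitions and Main Results}

Throughout, $\nu$ is a probability measure with full support on $\Sigma^n$, where $\Sigma$ is finite and $n\ge2$. Expectation, variance and entropy refer to $\nu$ unless marked otherwise, and $\Ent\psi=\E[\psi\log\psi]-\E\psi\log\E\psi$. A \emph{density} is a function $\psi\ge0$ with $\E\psi=1$.

\paragraph{Glauber dynamics.} Let $P_j$ be the conditional expectation given all coordinates except $j$. Put $L_j=P_j-I$, $L=\sum_jL_j$, $\cE_j(g)=\E(L_jg)^2$ and $\cE=\sum_j\cE_j$. The log-Sobolev inequality with constant $\rho$ states that $\rho\Ent(g^2)\le2\cE(g)$ for all $g$. It implies the Poincar\'e inequality $\rho\Var g\le\cE(g)$.

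\paragraph{Lattice fields.} Let $\Lambda=\{1,\dots,N\}^d$ and $n=N^d$. For $Q\subset\mathbb Z^d$, let $\partial Q$ be its outer vertex boundary. We call a measure $\nu$ on $\Sigma^\Lambda$ a \emph{lattice field} if, whenever $Q\cup\partial Q\subset\Lambda$, the conditional law of $X_Q$ given the other coordinates depends only on $\xi=X_{\partial Q}$. We write $\nu_Q^\xi$ for this law. For a cube $Q$, we denote by $3Q$ the concentric cube with three times the side length, and by $Q^{(r)}$ the set of sites of $Q$ at distance more than $r$ from $\partial Q$.

\paragraph{Influences of sets.} For $T\subset[n]$ and $F:\Sigma^n\to\mathbb R$, let
\[ M_TF(x)=\max\{F(y):y=x\text{ outside }T\},\qquad \osc_TF=M_TF+M_T(-F). \]

\begin{definition}
The influence of $T$ on $F$, and the largest influence per capita, are
\[ I_T(F)=\E\osc_TF,\qquad I_*(F)=\max_{T\ne\emptyset}\frac{I_T(F)}{|T|}. \]
\end{definition}

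For a Boolean function, $I_T$ is the probability that the votes outside $T$ leave the outcome undecided. We write $I_j$ for $I_{\{j\}}$; this is the influence studied in \cite{KLMM}.

\subsection{Main Results}

We consider three classes of measures. The first is that of \cite{KLMM}.

\begin{assumption}[Log-Sobolev inequality]\label{a1}
The measure $\nu$ is a Markov random field on a graph of maximum degree $\Delta$, with $|\Sigma|=q$. We have $\nu(x)\le b\,\nu(y)$ whenever $x$ and $y$ differ at one site. The log-Sobolev inequality holds with constant $\rho\in(0,1]$.
\end{assumption}

The second is scale invariant, and allows a divergent susceptibility.

\begin{assumption}[Harnack inequality]\label{a2}
The measure $\nu$ is a lattice field. For every cube $Q$ with $3Q\cup\partial(3Q)\subset\Lambda$, all boundary conditions $\xi,\xi'$ and all $\zeta\in\Sigma^Q$,
\[ \nu_{3Q}^{\xi}(X_Q=\zeta)\le K\,\nu_{3Q}^{\xi'}(X_Q=\zeta). \]
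\end{assumption}

The third concerns only typical boundary conditions, so it can hold in one phase of a model that has several.

\begin{assumption}[Mixing on average]\label{a3}
The measure $\nu$ is a lattice field. For every cube $Q$ with $Q\cup\partial Q\subset\Lambda$ and every $r\ge1$,
\[ \E\, d_{TV}\big(\mathrm{law}(X_{Q^{(r)}}\mid X_{\partial Q}),\ \mathrm{law}(X_{Q^{(r)}})\big)\le K|Q|^2e^{-r/K}. \]
\end{assumption}

The constants $c,C>0$ depend only on $(q,b,\Delta,\rho)$ under Assumption~\ref{a1}, and only on $(d,K)$ under the other two.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{a1} or Assumption~\ref{a2}, every $F:\Sigma^n\to[0,1]$ satisfies
\begin{equation}\label{eq:main}
\Var F\le\frac{Cn}{\log^2n}\,I_*(F).
\end{equation}
Under Assumption~\ref{a3} the same holds with $1/n$ added to the right side.
\end{theorem}

We deduce this from a bound on the total influence of functions that no small set can affect.

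\begin{theorem}\label{thm:total}
Let Assumption~\ref{a1} hold and let $0<\eta\le1/20$. If $F:\Sigma^n\to[0,1]$ satisfies $I_T(F)\le n^{-\eta}$ whenever $|T|\le n^{19/20}$, then
\[ \Var F\le\frac{C_\eta}{\log^2n}\sum_{j=1}^nI_j(F). \]
\end{theorem}

\subsection{Applications to voting}

Let $f:\Sigma^n\to\{0,1\}$. A coalition $S$ \emph{forces} the outcome $a$ at $x$ if $f(y)=a$ for some $y$ that equals $x$ outside $S$. We do not assume that $f$ is monotone.

\begin{corollary}\label{cor:coal}
Let $\nu$ satisfy one of Assumptions~\ref{a1}--\ref{a3}, and let $0<\eps\le1/2$. For every $f:\Sigma^n\to\{0,1\}$ there are an outcome $a$ and a coalition $S$ that forces $a$ with probability at least $1-\eps$, where
\[ |S|\le C\,\frac{\log(1/\eps)}{\eps}\cdot\frac n{\log^2n}. \]
\end{corollary}

Each class contains the uniform measure on $\{0,1\}^n$. So by \cite{AL}, the order in $n$ cannot be improved for any of the three classes. The outcome cannot be prescribed either: forcing the tribes function to $0$ takes $\Omega(n/\log n)$ voters.

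\begin{corollary}\label{cor:ising}
Consider the nearest-neighbor ferromagnetic Ising model on $\mathbb Z^d$ at inverse temperature $\beta$. The conclusion of Corollary~\ref{cor:coal} holds for the spins in $\Lambda$ in the following cases.
\begin{enumerate}
\item $d=2$ and $\beta\le\beta_c$, with any boundary condition and any site-dependent external field. Here $C$ is an absolute constant.
\item $d\ge2$ and $\beta\ne\beta_c$, in the zero-field plus state or minus state. Here $C=C(d,\beta)$.
\end{enumerate}
A zero-field Gibbs state on $\mathbb Z^2$ admits such coalitions of size $o(n)$, for all rules and all $\eps$, if and only if it is extremal.
\end{corollary}

We leave the critical point in dimension $d\ge3$ open.

\subsection{Comparison to earlier work}

Under Assumption~\ref{a1}, the paper \cite{KLMM} finds a single voter with influence $\Omega(\Var f\cdot\log n/n)$. For monotone rules, it finds $O(n/\log n)$ voters who can force any outcome of probability bounded below. Chen, Chen and Zhang \cite{CCZ} remove the degree bound under a Dobrushin-type condition, and prove further isoperimetric inequalities. Both works require a log-Sobolev constant independent of $n$. This fails at the critical point, as one sees by testing the Poincar\'e inequality on the magnetization.

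Graham and Grimmett \cite{GG} prove a KKL theorem for monotone measures at every temperature. It concerns \emph{conditioning} on votes, which also changes the votes outside the coalition. As explained in \cite{KLMM}, it gives no coalition in the present sense.

Independent voters with arbitrary alphabets satisfy Assumption~\ref{a2} with $K=1$. For them, Friedgut \cite{Fri04} conjectured that $o(n)$ voters can force some outcome. Chattopadhyay and Gurumukhani \cite{CG} recently proved this with the bound $O(n/\sqrt{\log n})$; see also \cite{Fri26}.

Several of our tools have classical sources. The use of extremizers to prove log-Sobolev inequalities goes back to Rothaus \cite{Rot}, and Lemma~\ref{lem:bochner} is a discrete Bakry--\'Emery computation \cite{BE}. The proof of Theorem~\ref{thm:total} is in the spirit of the Helffer--Sj\"ostrand formula \cite{HS}. Lemma~\ref{lem:product} uses the reduction to bits of Bourgain, Kahn, Kalai, Katznelson and Linial \cite{BKKKL}. Changing a field on an independent random set is related to the $\eps$-movability of Broman and Steif \cite{BS}.

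\section{Proof of Main Results}

Section~\ref{sec:func} proves the functional inequality. Section~\ref{sec:infl} derives Theorem~\ref{thm:total} from it, and Theorem~\ref{thm:main} under Assumption~\ref{a1}. Section~\ref{sec:lattice} treats lattice fields, and Section~\ref{sec:coal} constructs the coalitions.

\subsection{Main functional inequality}\label{sec:func}

Assumption~\ref{a1} holds throughout this subsection. For $G\ge0$ and $m>0$ define
\[ \Cp_m(G)=\max_{S\subset[n]}\frac{\E M_SG}{1+|S|/m}\ \ge\ \E G. \]
This measures how large an adversary can make $G$ by rewriting a fixed set of about $m$ sites. For a density $\psi$, the entropy inequality and the log-Sobolev inequality give
\begin{equation}\label{eq:lsi}
\E[\psi\log G]\le\log\E G+\Ent\psi\le\log\E G+\frac2\rho\,\cE(\sqrt\psi).
\end{equation}
Replacing $\E G$ by $\Cp_m(G)$ gains a factor $\log n$.

\begin{theorem}\label{thm:func}
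There are $A$ and $n_0$, depending only on $q,b,\Delta,\rho$, such that for $n\ge n_0$, every $G>0$ and every density $\psi$,
\[ \E[\psi\log G]\le\log\Cp_{n^{9/10}}(G)+\frac A{\log n}\,\cE(\sqrt\psi)+n^{-1/30}. \]
\end{theorem}

We maximize the difference between the two sides, with a small reward for entropy. The reward forces the maximizing density to satisfy a log-Sobolev inequality of its own (Lemma~\ref{lem:ground}). The part of its energy that comes from rare, large derivatives then decays at rate $\log n$ under the heat flow (Lemma~\ref{lem:bochner}), so at a maximizer this part is small. The rest of the energy lies on few sites or consists of tiny derivatives, and the adversary can remove it cheaply (Lemmas~\ref{lem:inf} and~\ref{lem:finite}).

\paragraph{Notation.} Identify $\Sigma$ with $\mathbb Z_q$. A \emph{move} at site $j$ is a pair $\alpha=(j,a)$ with $a\ne0$, and its reverse is $\bar\alpha=(j,-a)$. Let $x^\alpha$ be $x$ with $a$ added to $x_j$, and let $g^\alpha(x)=g(x^\alpha)$. Let $c_\alpha(x)\in[1/(qb),1]$ be the probability that resampling site $j$ takes $x$ to $x^\alpha$. It depends only on $x_j$ and the neighboring coordinates. We have $\nu(x)c_\alpha(x)=\nu(x^\alpha)c_{\bar\alpha}(x^\alpha)$ and
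\[ Lg=\sum_\alpha c_\alpha(g^\alpha-g),\qquad \cE(g)=\frac12\sum_\alpha\E\,c_\alpha(g^\alpha-g)^2. \]
For a density $\psi$ put
\[ W(\psi)=\cE(\sqrt\psi)-\frac\rho4\Ent\psi,\qquad\text{so that}\qquad\frac12\cE(\sqrt\psi)\le W(\psi)\le\cE(\sqrt\psi). \]
When $\psi>0$ we write $u=\sqrt\psi$, $r_\alpha=u^\alpha/u$ and $\ell_\alpha=\log r_\alpha$. We also put $\omega(r)=(1-r)^2(r+1/r)$ and
\[ \cE^u(g)=\frac12\sum_\alpha\E\,c_\alpha uu^\alpha(g^\alpha-g)^2,\qquad D=\sum_\alpha\E[\psi\,\omega(r_\alpha)]. \]

\begin{lemma}\label{lem:ground}
Let $\lambda>0$ and $V:\Sigma^n\to\mathbb R$. Suppose that $\psi>0$ maximizes $\E[\psi V]-\lambda W(\psi)$ among densities. Then $\frac\rho4\Ent_{\psi\nu}(z^2)\le\cE^u(z)$ for all $z$.
\end{lemma}

\begin{proof}
Let $\Xi$ be the maximum. By homogeneity and the bound $\cE(|v|)\le\cE(v)$, every $v$ satisfies
\[ \E[Vv^2]-\lambda\cE(v)+\tfrac{\lambda\rho}4\Ent(v^2)\le\Xi\,\E v^2, \]
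with equality at $v=u$. Differentiating at $u$ gives $V+\lambda Lu/u+\frac{\lambda\rho}4\log\psi=\Xi$. Now take $v=uz$ and substitute the identities
\[ \cE(uz)=\cE^u(z)-\E[z^2uLu],\qquad \Ent(\psi z^2)=\Ent_{\psi\nu}(z^2)+\E[\psi z^2\log\psi].\qedhere \]
\end{proof}

\begin{lemma}\label{lem:bochner}
Let $\psi>0$ be a density and let $\psi_t=\psi+tL\psi$. Then
\[ \frac d{dt}\Big|_{t=0}W(\psi_t)\le-c\sum_\gamma\cE^u(\ell_\gamma)-cD+C\cE(u). \]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:double}
\frac d{dt}\Big|_{t=0}\cE(\sqrt{\psi_t})=-\E\Big[L\psi\,\frac{Lu}u\Big]=\sum_{\alpha,\gamma}\E\big[c_\alpha c_\gamma\,\psi(1-r_\alpha)(r_\gamma^2-1)\big].
\end{equation}
Call two moves \emph{near} if their sites are equal or adjacent, and \emph{far} otherwise.

For far moves, the weight $\nu c_\alpha c_\gamma$ is the same for the four triples
\[ (x,\alpha,\gamma),\quad(x^\alpha,\bar\alpha,\gamma),\quad(x^\gamma,\alpha,\bar\gamma),\quad(x^{\alpha\gamma},\bar\alpha,\bar\gamma). \]
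Write $s=r_\gamma(x)$ and $s'=r_\gamma(x^\alpha)$. The values of $\psi(1-r_\alpha)(r_\gamma^2-1)$ at the first and third triples add up to $uu^\alpha(s'-s)(s-1/s)$. At the second and fourth they add up to $uu^\alpha(s-s')(s'-1/s')$. The total is
\[ -uu^\alpha(s-s')^2\Big(1+\frac1{ss'}\Big)\le-uu^\alpha(\log s-\log s')^2. \]
Split $\sum_\gamma\cE^u(\ell_\gamma)=Z_{\rm far}+Z_{\rm near}$ according to the pair $(\alpha,\gamma)$. We have shown that far pairs contribute at most $-cZ_{\rm far}$ to \eqref{eq:double}.

For near pairs with $\alpha\ne\gamma$, use $1-r_\alpha\le1$ to get
\[ (1-r_\alpha)(r_\gamma^2-1)\le(r_\gamma-1)^2+2|1-r_\alpha||1-r_\gamma|. \]
These pairs contribute at most $C\cE(u)$. A pair with $\alpha=\gamma$ contributes $-\E[c_\alpha^2\psi(1-r_\alpha)^2(1+r_\alpha)]$. By reversibility, the sum $\sum_\alpha\E[c_\alpha(u-u^\alpha)^2r_\alpha]$ is unchanged if $r_\alpha$ is replaced by $1/r_\alpha$. So the pairs with $\alpha=\gamma$ contribute at most $-cD$.

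Next, $r'\log^2r\le C(\omega(r)+\omega(r'))$ for all $r,r'>0$. For $r'\le2$ this follows from $\log^2r\le\omega(r)$, and for $r'>2$ from $r'\log^2r\le r'^2+\log^4r$. By reversibility again,
\[ Z_{\rm near}\le2\sum_{\alpha,\gamma\text{ near}}\E[c_\alpha\psi\,r_\alpha\ell_\gamma^2]\le CD. \]
Hence \eqref{eq:double} is at most $-c(Z_{\rm far}+Z_{\rm near})-cD+C\cE(u)$, after decreasing $c$. Finally, for every $\kappa>0$,
\[ -\frac d{dt}\Big|_{t=0}\Ent\psi_t=\sum_\alpha\E[c_\alpha\psi(r_\alpha^2-1)\log r_\alpha]\le\kappa D+C_\kappa\cE(u), \]
because $(r^2-1)\log r\le\kappa\,\omega(r)+C_\kappa(1-r)^2$. Take $\kappa$ small.
\end{proof}

In the next two lemmas $\psi$ moves toward equilibrium, and the adversary adjusts $G$ to compensate. We will use two bounds. Always $M_SP_jG\le M_{S\cup\{j\}}G$. If $j$ is neither in $S$ nor adjacent to it, the Markov property gives $M_SP_jG\le P_jM_SG$. Consequently
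\begin{equation}\label{eq:cone}
\E M_SP_jG\le\begin{cases}\E M_{S\cup\{j\}}G&\text{if $j$ has a neighbor in $S$,}\\ \E M_SG&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:inf}
Let $G>0$ and let $\psi_t$ be as in Lemma~\ref{lem:bochner}. Given $\delta_1,\dots,\delta_n\ge0$, put $\theta_j=e^{4\delta_j}-1$ and
\[ G_t=G+tLG+t\sum_j\theta_j(M_jG-G). \]
Then $\Cp_{m/(1+\Delta t)}(G_t)\le(1+t\sum_j\theta_j/m)\Cp_m(G)$ for small $t\ge0$, and
\[ \frac d{dt}\Big|_{t=0}\E[\psi_t\log G_t]\ge-16\sum_j\sum_{\alpha\text{ at }j}\E\big[\psi(|\ell_\alpha|-\delta_j)_+^2\big]. \]
\end{lemma}

\begin{proof}
For small $t$, the function $G_t$ is a convex combination of $G$, the $P_jG$ and the $M_jG$. By \eqref{eq:cone},
\[ \E M_SG_t\le\Cp_m(G)\Big(1+\frac{|S|+t\Delta|S|+t\sum_j\theta_j}m\Big), \]
which gives the first claim.

Let $v_\alpha=\log(G^\alpha/G)$. The derivative in the second claim is at least
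\[ \sum_j\sum_{\alpha\text{ at }j}\E\,c_\alpha\psi\big[v_\alpha+e^{v_\alpha}-1+\theta_j(e^{v_\alpha}-1)_+\big]. \]
Pair $(x,\alpha)$ with $(x^\alpha,\bar\alpha)$, labeled so that $v=v_\alpha(x)\ge0$. Let $r=r_\alpha(x)$ and $p=2r^2-1$. Since $e^{-v}-1\ge-v$, the pair contributes at least $\nu(x)c_\alpha(x)\psi(x)$ times
\[ (1+\theta_j)(e^v-1)-pv. \]
This is nonnegative if $p\le1+\theta_j$. Otherwise put $y=\log p-4\delta_j>0$. The minimum over $v$ is $-p(y-1+e^{-y})\ge-py^2/2$. As $p\le2r^2$ and $p\le r^4$, this is at least $-16r^2(\log r-\delta_j)_+^2$. Since $\psi(x)r^2=\psi(x^\alpha)$, the loss is covered by the term of $(x^\alpha,\bar\alpha)$ in the stated bound.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $n$ be large and $R=\log^2n$. Let $G>0$, let $\psi>0$ be a density, and let $T\subset[n]$ and $0<\delta<1$. Put
\begin{equation}\label{eq:H}
H=\sum_{j\notin T}\sum_{\alpha\text{ at }j}\E\big[\psi(|\ell_\alpha|-\delta)_+^2\big].
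\end{equation}
There are a density $\psi'$ and a function $G'>0$ such that
\begin{align*}
\cE(\sqrt{\psi'})&\le\cE(\sqrt\psi)/8,\\
\E[\psi'\log G']&\ge\E[\psi\log G]-CH,\\
\Cp_{m/R}(G')&\le\big(1+CR(n\delta+|T|)/m\big)\Cp_m(G)\quad\text{for all }m>0.
\end{align*}
\end{lemma}

\begin{proof}
We evolve $\psi$ and $G$ together with thresholds $s_j\in[0,1]$. Initially $s_j=1$ on $T$ and $s_j=\delta$ elsewhere. For the current $u=\sqrt\psi$ define
\[ h_j=\sum_{\alpha\text{ at }j}\E(u-e^{s_j}u^\alpha)_+^2\quad\text{if }s_j<1,\qquad h_j=0\quad\text{if }s_j=1. \]
Initially $\sum_jh_j\le H$. An \emph{update at $k$} has strength $\theta=\min(1,8\sqrt{qb}\,s_k)$ and makes the replacements
\[ \psi\leftarrow P_k\psi,\qquad G\leftarrow(1-\theta)P_kG+\theta M_kG,\qquad s_j\leftarrow\min(1,s_j+s_k)\ \text{ for neighbors $j$ of $k$.} \]
It has three properties.

\smallskip\noindent\emph{(a) $\Ent\psi$ drops by at least $\cE_k(u)$.} Apply the inequality $\Ent(u^2)\ge\Var u$, valid for $u\ge0$, to the conditional law of site $k$.

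\smallskip\noindent\emph{(b) $\E[\psi\log G]$ drops by at most $Ch_k$.} There is no drop if $\theta=1$, so let $\theta<1$. Fix the coordinates other than $k$. Let $\chi=\psi/P_k\psi\le qb$ and $a=\max|\chi-1|$. If $a\le\theta$, then $\chi\ge1-\theta$, so $P_k(\chi G)\le(1-\theta)P_kG+\theta M_kG$. By Jensen's inequality nothing is lost. If $a>\theta$, the entropy inequality gives $P_k(\chi\log G)\le\log P_kG+a^2$, while
\[ \max\sqrt\chi-e^{s_k}\min\sqrt\chi\ge\frac a{2\sqrt{qb}}-2s_k\ge\frac a{4\sqrt{qb}}. \]
So the loss $a^2P_k\psi$ is at most $C\sum_{\alpha\text{ at }k}P_k(u-e^{s_k}u^\alpha)_+^2$. Now average over the other coordinates.

\smallskip\noindent\emph{(c) For a neighbor $j$ of $k$, the new $h_j$ is at most $C(h_j+h_k)$. No other $h_j$ increases.} The new $h_k$ is zero. If $j\ne k$ is not a neighbor of $k$, then $P_k$ commutes with moves at $j$. Jensen's inequality applies because $(y,y')\mapsto(\sqrt y-\sqrt{y'})_+^2$ is convex. Now let $j$ be a neighbor with $s_j+s_k<1$, and let $\alpha$ be a move at $j$. Given $x$, let $y$ maximize $u$ among the points equal to $x$ outside $k$. Let $y'$ minimize $u$ among the points equal to $x^\alpha$ outside $k$. Then
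\[ \sqrt{P_k\psi(x)}-e^{s_j+s_k}\sqrt{P_k\psi(x^\alpha)}\le\big[u(y)-e^{s_j}u(y^\alpha)\big]+e^{s_j}\big[u(y^\alpha)-e^{s_k}u(y')\big]. \]
Square the positive parts and average over $x$. The maps $x\mapsto y$ and $x\mapsto y^\alpha$ are at most $q$-to-one, and change $\nu$ by a factor of at most $b^2$. This proves (c).

\smallskip
Now update each site at the times of an independent rate-one Poisson process on $[0,\tau]$, where $\tau=64/\rho$. By (c) and Gr\"onwall's inequality, the means of $\sum_jh_j$ and $\sum_js_j$ grow by at most a constant factor. Hence the total loss in (b) has mean at most $CH$, and the sum $\Theta$ of all strengths has mean at most $C(n\delta+|T|)$. By (a), the time integral of the energy has mean at most the initial entropy, which is at most $2/\rho$ times the initial energy.

Define the \emph{cone} of a site $i$ as follows. Start from $\{i\}$, go through the updates in reverse order, and add each updated site that has a neighbor in the current set. The size of the cone is dominated by a Yule process of rate $\Delta$ at time $\tau$, which is geometric with mean $e^{\Delta\tau}$. So with probability $1-o(1)$, all $n$ cones have size at most $R$.

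By Markov's inequality we can fix a realization in which this holds, and in which the total loss, $\Theta$ and the energy integral are each at most four times their mean. At some time the energy is then at most $1/8$ of its initial value. Let $(\psi',G')$ be the state at that time. The first two claims follow.

For the third, apply \eqref{eq:cone} to the updates in reverse order. This bounds $\E M_SG'$ by the average of $\E M_{S^*}G$ over a random set $S^*$. The set starts from $S$. An updated site joins it if it has a neighbor in the current set, and also if an independent coin of bias $\theta$ marks the update. Thus $S^*$ lies in the union of the cones of $S$ and of the marked sites, and its mean size is at most $R(|S|+\Theta)$. Therefore
\[ \E M_SG'\le\Cp_m(G)(1+R\Theta/m)(1+R|S|/m).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:func}]
The constants below do not depend on $A\ge1$, and $n$ is large in terms of $A$. Let $\lambda_0=A/\log n$ and $\lambda_1=8/\rho$, and define $B$ by $2^B=\log^2n$. For $\lambda\in[\lambda_0,\lambda_1]$ put $m(\lambda)=n^{9/10}(\lambda_0/\lambda)^B$. Then $m(\lambda)\ge n^{4/5}$. Define
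\[ \Phi(\lambda,G,\psi)=\E[\psi\log G]-\log\Cp_{m(\lambda)}(G)-\lambda W(\psi). \]
It suffices to prove $\Phi\le n^{-1/30}$ and then take $\lambda=\lambda_0$.

\smallskip\noindent\emph{The maximizer.} Scaling $G$ does not change $\Phi$, so we may let both $G$ and $\psi$ range over densities, with $0\log0=0$. Then $\Phi$ is upper semicontinuous on a compact set, and has a maximizer $(\lambda,G,\psi)$. We may assume that the maximum is positive. By \eqref{eq:lsi},
\begin{equation}\label{eq:Phi}
\Phi\le(2/\rho-\lambda/2)\,\cE(\sqrt\psi),
\end{equation}
so $2\lambda<\lambda_1$.

We claim that $\psi>0$, and hence $G>0$. If not, $\psi$ vanishes at exactly one endpoint of some move. Replace $\psi$ and $G$ by $(1-t)\psi+t$ and $(1-t)G+t$. The energy decreases by order $\sqrt t$, and all other terms change by $O(t\log(1/t))$. This contradicts maximality.

Write $U=\cE(u)$ and $m=m(\lambda)$. Set
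\[ \delta=n^{-1/4},\qquad T=\{j:\cE_j(u)\ge n^{-3/5}\}, \]
and define $H$ by \eqref{eq:H}. Note that $|T|\le n^{3/5}U$. For a move $\alpha$ at $j\notin T$, let $z=(|\ell_\alpha|-\delta)_+$. On the support of $z$ we have $|1-r_\alpha|\ge\delta/2$. So this support has $\psi\nu$-measure at most $C\delta^{-2}\cE_j(u)\le Cn^{-1/10}$. By Jensen's inequality, $\Ent_{\psi\nu}(z^2)\ge c\,\E[\psi z^2]\log n$. Since $\cE^u(z)\le\cE^u(\ell_\alpha)$, Lemma~\ref{lem:ground} gives
\begin{equation}\label{eq:gain}
\sum_\alpha\cE^u(\ell_\alpha)\ge cH\log n.
\end{equation}

\smallskip\noindent\emph{First comparison.} Apply Lemma~\ref{lem:inf} with $\delta_j=\delta$ outside $T$ and $\delta_j=\frac1{40}\log n$ on $T$. Then
\[ \frac1m\sum_j\theta_j\le\frac{Cn^{3/4}+n^{1/10}|T|}{n^{4/5}}\le Cn^{-1/20}(1+U). \]
For $j\in T$ and all $r>0$ we have $(|\log r|-\delta_j)_+^2\le Cn^{-1/80}\omega(r)$. Put $\lambda_t'=\lambda(1+\Delta t)^{1/B}$, so that $m(\lambda_t')=m/(1+\Delta t)$. For small $t>0$, the value $\Phi(\lambda_t',G_t,\psi_t)$ does not exceed the maximum. Letting $t\downarrow0$ and using Lemmas~\ref{lem:bochner} and~\ref{lem:inf} with \eqref{eq:gain}, we get
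\[ 0\ge-16H-Cn^{-1/80}D-Cn^{-1/20}(1+U)-\Delta\lambda U+\lambda\,(cH\log n+cD-CU). \]
Recall that $\lambda\log n\ge A$. For large $A$ and $n$, the first two terms are absorbed by the positive ones. We obtain
\begin{equation}\label{eq:Hsmall}
H\le C\Big(\frac U{\log n}+n^{-1/20}\Big).
\end{equation}

\smallskip\noindent\emph{Second comparison.} Take $\psi'$ and $G'$ from Lemma~\ref{lem:finite}. We have $m(2\lambda)=m/R$ and $\lambda W(\psi)-2\lambda W(\psi')\ge\lambda U/4$. By \eqref{eq:Hsmall},
\[ 0\ge\Phi(2\lambda,G',\psi')-\Phi(\lambda,G,\psi)\ge\frac{\lambda U}4-\frac{CU}{\log n}-Cn^{-1/20}(1+U)\log^2n. \]
For large $A$ and $n$ this forces $U\le Cn^{-1/20}\log^3n$. By \eqref{eq:Phi}, the maximum is at most $n^{-1/30}$.
\end{proof}

\subsection{Influence inequalities}\label{sec:infl}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
For bounded $n$ the Poincar\'e inequality suffices, so let $n$ be large. Put $G_j=|L_jF|\le1$. Since $M_SG_j\le\osc_{S\cup\{j\}}F$, we have $\E M_SG_j\le n^{-\eta}$ when $|S|+1\le n^{19/20}$. For larger $S$ we have $1+|S|/n^{9/10}\ge n^{1/20}$. Hence $\Cp_{n^{9/10}}(G_j)\le n^{-\eta}$.

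Apply Theorem~\ref{thm:func} to $G=1+n^{\eta/2}G_j$. By concavity, $\log G\ge\frac\eta2G_j\log n$. So for every density $\psi$,
\[ \frac\eta2\,\E[\psi G_j]\log n\le n^{-\eta/2}+\frac A{\log n}\cE(\sqrt\psi)+n^{-1/30}. \]
Taking $\psi$ proportional to $v^2$ gives
\begin{equation}\label{eq:hardy}
\E[G_jv^2]\le\frac{C_\eta}{\log^2n}\big(\cE(v)+\E v^2\big)\qquad\text{for all }v.
\end{equation}

Let $\varphi$ solve $-L\varphi=F-\E F$. Then $\|L\varphi\|_2^2=\Var F$, and $\cE(\varphi)\le\Var F/\rho$ by the Poincar\'e inequality. The operators $-L_j$ are orthogonal projections. If $j$ and $k$ are distinct and not adjacent, they commute, and $\|L_kL_j\varphi\|_2^2=\langle L_j\varphi,L_k\varphi\rangle$. The sum of these terms is at most $\|L\varphi\|_2^2+\Delta\cE(\varphi)$. For the remaining pairs use $\|L_kL_j\varphi\|_2\le\|L_j\varphi\|_2$. This gives
\[ \sum_j\cE(L_j\varphi)\le\|L\varphi\|_2^2+(2\Delta+1)\cE(\varphi)\le C\Var F. \]
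Now $\Var F=\sum_j\langle L_jF,L_j\varphi\rangle$. By Cauchy--Schwarz and \eqref{eq:hardy} with $v=L_j\varphi$,
\[ (\Var F)^2\le\Big(\sum_j\E G_j\Big)\Big(\sum_j\E[G_j(L_j\varphi)^2]\Big)\le\frac{C_\eta\Var F}{\log^2n}\sum_jI_j(F).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} under Assumption~\ref{a1}]
If $I_*(F)>n^{-0.99}$, then \eqref{eq:main} holds because $\Var F\le1$. Otherwise Theorem~\ref{thm:total} applies with $\eta=1/25$, and $\sum_jI_j(F)\le nI_*(F)$.
\end{proof}

For lattice fields we will treat whole blocks of sites as single coordinates. This requires a version of Theorem~\ref{thm:total} that does not depend on the alphabet.

\begin{lemma}\label{lem:product}
Let $0<\eta\le1/20$ and let $n$ be large in terms of $\eta$. Let $F$ be a $[0,1]$-valued function on a product of at most $n$ finite probability spaces with full support. If $I_T(F)\le n^{-\eta}$ whenever $|T|\le n^{0.96}$, then $\Var F\le C_\eta\sum_jI_j(F)/\log^2n$.
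\end{lemma}

\begin{proof}
By approximation, we may assume that every factor is uniform on $\{0,\dots,2^k-1\}$ with $k$ large, and that the bound on $I_T$ is $2n^{-\eta}$.

Sort the values of $F$ increasingly along every line in direction $j$. This preserves the variance, and preserves $I_T$ if $j\in T$. If $j\notin T$, fix the coordinates outside $T\cup\{j\}$, and view $F$ as a matrix with rows indexed by $x_T$ and columns by $x_j$. After sorting, the number of columns with an entry above a given level is the largest number of such entries in one row. This number has therefore not increased. So the sum of the column maxima does not increase, and likewise the sum of the column minima does not decrease. Thus $I_T$ does not increase. Sorting preserves monotonicity in the other directions, so we may assume that $F$ is monotone.

Write each coordinate in binary. By monotonicity, the $i$th most significant bit of $x_j$ has influence at most $2^{1-i}I_j(F)$. Let $F'$ be the conditional expectation of $F$ given the first $\lceil\log_2n\rceil$ bits of every coordinate. By the Efron--Stein inequality,
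\[ \Var F\le\Var F'+\frac2n\sum_jI_j(F). \]
View $F'$ as a function of $n'=n\lceil\log_2n\rceil$ uniform bits. Its total influence is at most $2\sum_jI_j(F)$. Any set of at most $(n')^{19/20}\le n^{0.96}$ bits has influence at most $2n^{-\eta}\le(n')^{-\eta/2}$. Now apply Theorem~\ref{thm:total} to $F'$.
\end{proof}

\subsection{Lattice fields}\label{sec:lattice}

A coupling of two boundary conditions with few disagreements is not enough for our purposes. The location of the disagreements usually depends on the configuration, so a fixed coalition cannot cover them. The next lemma makes the location independent of the configuration. At each scale we pick one cell at random and make the two configurations agree on all of it. The other cells absorb the resulting bias.

\begin{lemma}\label{lem:carpet}
Under Assumption~\ref{a2} there is an integer $w\ge2$, depending only on $K$, with the following property. Let $Q$ be a cube of side $w^i-1$ with $Q\cup\partial Q\subset\Lambda$. There is a law for a random set $S\subset Q$, with $\E|S|\le Cw^{i(d-c)}$, such that for all $\xi,\xi'$ one can couple $X\sim\nu_Q^\xi$, $Y\sim\nu_Q^{\xi'}$ and $S$ so that
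\[ S\text{ is independent of }X,\qquad X=Y\text{ on }Q\setminus S. \]
\end{lemma}

\begin{proof}
Let $k=\lceil K^3\rceil+1$ and $w=7k$. For $i=1$ take $S=Q$. For $i\ge2$, put $s=w^{i-1}$ and choose coordinates so that $Q=\{1,\dots,ws-1\}^d$. Let $\Gamma$ be the set of sites of $Q$ with some coordinate divisible by $s$. It cuts $Q$ into $w^d$ cells of side $s-1$. For $1\le j\le k$, let $Q_j$ be the cell inside the cube
\[ \bar Q_j=\{(7j-4)s,\dots,(7j-3)s\}^d. \]
The cubes $3\bar Q_j$ lie in $Q$ and are at distance at least $2$ from each other. Let $J$ be uniform on $\{1,\dots,k\}$.

We claim that $X_\Gamma$, $Y_\Gamma$ and $J$ can be coupled so that $J$ is independent of $X_\Gamma$ and $X=Y$ on $\partial Q_J$. By Strassen's theorem \cite{Str}, which here is the weighted form of Hall's theorem, it suffices to check the following. For all sets $E_j\subset\Sigma^{\partial Q_j}$, if $a_j=\Pr[X_{\partial Q_j}\in E_j]$ and $a=\frac1k\sum_ja_j$, then
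\begin{equation}\label{eq:hall}
\Pr[Y_{\partial Q_j}\notin E_j\text{ for all }j]\le1-a.
\end{equation}
Condition on $Y$ outside the cubes $3\bar Q_j$. The events $Y_{\partial Q_j}\in E_j$ become independent. By Assumption~\ref{a2}, their probabilities $p_j$ satisfy $p_j\ge a_j/K$ and $1-p_j\le K(1-a_j)$. Therefore
\[ \prod_j(1-p_j)\le\min\big\{e^{-ka/K},\ (K(1-a))^k\big\}. \]
If $1-a\le K^{-2}$, the second term is at most $K^2(1-a)^2\le1-a$. Otherwise $-\log(1-a)\le a/(1-a)\le K^2a\le ka/K$, so the first term is at most $1-a$. This proves \eqref{eq:hall} and the claim.

Given $(X_\Gamma,Y_\Gamma,J)$, fill in the cells independently. In $Q_J$ the two boundary conditions agree, and we take $X=Y$. In every other cell $Q'$ use the coupling from the induction hypothesis, with its set $S_{Q'}$. The Markov property shows that $X$ and $Y$ have the right laws. Put
\[ S=\Gamma\cup\bigcup_{Q'\ne Q_J}S_{Q'}. \]
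The law of $S_{Q'}$ does not depend on the boundary conditions, and $S_{Q'}$ is conditionally independent of $X_{Q'}$. Since $J$ is independent of $X_\Gamma$, it follows that $S$ is independent of $X$, and that its law does not depend on $\xi,\xi'$. Finally, $\sigma_i=\E|S|/w^{id}$ satisfies $\sigma_i\le dw^{1-i}+(1-w^{-d})\sigma_{i-1}$, so it decays exponentially in $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} under Assumption~\ref{a2} or~\ref{a3}]
Since $\Var F\le I_{[n]}(F)\le nI_*(F)$, we may assume that $n$ is large. Since $\Var F\le1$, we may assume that $I_*(F)\le\log^2n/n$.

Choose $s$ of the form $w^i-1$ with $cN^{1/50}\le s\le N^{1/50}$, taking $w=2$ under Assumption~\ref{a3}. Pack $\Lambda$ with cubes $Q_1,Q_2,\dots$ of side $s$, separated by walls of width one, with their boundaries inside $\Lambda$. The remaining set $\Gamma$ has at most $Cn/s$ sites. Given $X_\Gamma$, the blocks $X_{Q_j}$ are independent.

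We claim that there are a random set $S$ with $\E|S|\le n^{1-c}$ and a function $\mathrm{err}\ge0$ such that
\begin{equation}\label{eq:transfer}
\E[G\mid X_\Gamma=\xi]\le\E_S\,\E M_SG+\mathrm{err}(\xi)\qquad\text{for all $\xi$ and all }G:\Sigma^\Lambda\to[0,1].
\end{equation}
Here $\mathrm{err}=0$ under Assumption~\ref{a2}, and $\E\,\mathrm{err}(X_\Gamma)\le n^{-3}$ under Assumption~\ref{a3}.

Under Assumption~\ref{a2}, let $S$ be the union of $\Gamma$ and independent sets from Lemma~\ref{lem:carpet}, one in each block. For any $\xi_0$, the lemma couples $X\sim\nu(\cdot\mid\xi_0)$ and $Y\sim\nu(\cdot\mid\xi)$ so that $G(Y)\le M_SG(X)$, with $S$ independent of $X$. Averaging over $\xi_0$ gives \eqref{eq:transfer}.

Under Assumption~\ref{a3}, let $r=\sqrt s$ and $S=\Lambda\setminus\bigcup_jQ_j^{(r)}$. Let $\mathrm{err}(\xi)$ be the total variation distance between the conditional and unconditional laws of $X_{\Lambda\setminus S}$. Then \eqref{eq:transfer} holds because $M_SG\ge G$ depends only on $X_{\Lambda\setminus S}$. The conditional law is a product over blocks. On average it is within $Kn^2e^{-r/K}$ of the product of the unconditional marginals, and hence so is the unconditional law. This bounds $\E\,\mathrm{err}$ and proves the claim.

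Applying \eqref{eq:transfer} to $F$ and to $1-F$ gives
\[ \Var\big(\E[F\mid X_\Gamma]\big)\le\E\big|\E[F\mid X_\Gamma]-\E F\big|\le n^{1-c}I_*(F)+\E\,\mathrm{err}. \]
Next let $T$ be a union of at most $n^{0.96}$ blocks, so that $|T|\le n^{0.98}$. Apply \eqref{eq:transfer} to $\osc_TF$, and use $M_S\osc_TF\le\osc_{S\cup T}F$:
\[ \E[\osc_TF\mid X_\Gamma=\xi]\le(n^{0.98}+n^{1-c})I_*(F)+\mathrm{err}(\xi). \]
If $\mathrm{err}(\xi)\le1/n$, this is at most $n^{-\eta}$ for a constant $\eta>0$. For such $\xi$, Lemma~\ref{lem:product} gives
\[ \Var(F\mid X_\Gamma=\xi)\le\frac C{\log^2n}\sum_j\E[\osc_{Q_j}F\mid X_\Gamma=\xi]. \]
The sum on the right has mean $\sum_jI_{Q_j}(F)\le nI_*(F)$. The other $\xi$ have probability at most $n\,\E\,\mathrm{err}$. By the law of total variance,
\[ \Var F\le\Big(\frac{Cn}{\log^2n}+n^{1-c}\Big)I_*(F)+(n+1)\,\E\,\mathrm{err}.\qedhere \]
\end{proof}

\subsection{Application to coalitions}\label{sec:coal}

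The next lemma holds for any measure $\nu$. It turns \eqref{eq:main} into a coupling, in the manner of Kantorovich duality.

\begin{lemma}\label{lem:dual}
Suppose that $\Var F\le\kappa I_*(F)+\eps/800$ for all $F:\Sigma^n\to[0,1]$. Let $U_0$ and $U_1$ be disjoint sets of measure at least $\eps$. Then there are random points $X,Y$ and random sets $S_0,S_1$ such that:
\begin{enumerate}
\item the law of $X$ is at least $\frac56\nu(\cdot\mid U_0)$, and the law of $Y$ is at least $\frac56\nu(\cdot\mid U_1)$;
\item $S_0$ is independent of $X$, and $S_1$ is independent of $Y$;
\item $X=Y$ outside $S_0\cup S_1$, and both $\E|S_0|$ and $\E|S_1|$ are at most $120\kappa/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\nu_a=\nu(\cdot\mid U_a)$. For a real function $F$ let $\osc F=\max F-\min F$. Rescaling the hypothesis gives $\Var F\le\kappa I_*(F)\osc F+\frac\eps{800}(\osc F)^2$. By Cauchy--Schwarz and the AM--GM inequality,
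\begin{equation}\label{eq:support}
\nu_1(F)-\nu_0(F)\le\sqrt{2\Var F/\eps}\le\frac{10\kappa}\eps I_*(F)+\frac1{10}\osc F.
\end{equation}
Call a Markov kernel a \emph{$T$-kernel} if it changes only coordinates in $T$. Then $I_T(F)$ is the maximum of $(\nu\Pi-\nu\Pi')(F)$ over $T$-kernels $\Pi,\Pi'$. Also, $\osc F$ is the maximum of $(\pi_0-\pi_1)(F)$ over probability measures $\pi_0,\pi_1$. So the right side of \eqref{eq:support} is the support function of a compact convex set, and by separation this set contains $\nu_1-\nu_0$. That is,
\[ \nu_1-\nu_0=\sum_T\lambda_T(\nu\Pi_T-\nu\Pi_T')+\frac{\pi_0-\pi_1}{10},\qquad\lambda_T\ge0,\qquad\sum_T\lambda_T|T|\le\frac{10\kappa}\eps. \]
Put $\mu_a=(10\nu_a+\pi_a+\nu)/12$ for $a=0,1$, and $\mu_t=(1-t)\mu_0+t\mu_1$. Then $\mu_t\ge\nu/12$. For a large integer $k$ and $0\le i<k$,
\begin{equation}\label{eq:step}
\mu_{i/k}+\frac5{6k}\sum_T\lambda_T(\nu\Pi_T-\nu)=\mu_{(i+1)/k}+\frac5{6k}\sum_T\lambda_T(\nu\Pi_T'-\nu).
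\end{equation}
The left side is the law of a point $Z_i$ produced as follows. Draw $X_i\sim\mu_{i/k}$. Independently draw a set $A_i$, equal to $T$ with probability $10\lambda_T/k$ and empty otherwise. If $A_i=T$, apply $\Pi_T$ to $X_i$ with probability $\nu(X_i)/(12\mu_{i/k}(X_i))$. In all other cases leave $X_i$ unchanged. The right side is produced in the same way from $X_{i+1}\sim\mu_{(i+1)/k}$ and an independent set $B_i$, using the kernels $\Pi_T'$.

By \eqref{eq:step} we can glue these experiments along the points $X_0,Z_0,X_1,Z_1,\dots,X_k$, so that given any one of these points, the two sides of it are independent. Then $A_i$ is independent of $(X_0,A_0,\dots,A_{i-1})$, and $B_i$ is independent of $(X_k,B_{i+1},\dots,B_{k-1})$. Take $X=X_0$, $Y=X_k$, $S_0=\bigcup_iA_i$ and $S_1=\bigcup_iB_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coal}]
If $n<800/\eps$, then $S=[n]$ satisfies the stated bound. Otherwise Theorem~\ref{thm:main} gives the hypothesis of Lemma~\ref{lem:dual}, with $\kappa=Cn/\log^2n$.

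Let $U_a(S)$ be the set of $x$ such that $f(y)=a$ for every $y$ equal to $x$ outside $S$. These sets shrink as $S$ grows. If $\nu(U_a(S))\le\eps$, then $S$ forces $1-a$ with probability at least $1-\eps$.

Start from $S=\emptyset$. As long as both $U_0(S)$ and $U_1(S)$ have measure above $\eps$, apply Lemma~\ref{lem:dual} to them. The events
\[ X\in U_0(S\cup S_0)\qquad\text{and}\qquad Y\in U_1(S\cup S_1) \]
are disjoint. Indeed, the point equal to $Y$ on $S_0$ and to $X$ elsewhere agrees with $X$ outside $S_0$ and with $Y$ outside $S_1$. If both events held, $f$ would take both values there.

So one of the events has probability at most $1/2$; say the first. By independence,
\[ \E\,\nu(U_0(S\cup S_0))\le\tfrac35\,\nu(U_0(S)). \]
By Markov's inequality, some realization of $S_0$ satisfies both $\nu(U_0(S\cup S_0))\le\frac45\nu(U_0(S))$ and $|S_0|\le600\kappa/\eps$. Add it to $S$. Each round multiplies $\nu(U_0(S))\nu(U_1(S))$ by at most $4/5$, so the process stops after $O(\log(1/\eps))$ rounds.
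\end{proof}

\section{Some examples}

Assumption~\ref{a1} covers all the examples of \cite{KLMM}. These include bounded-degree fields with bounded marginals that satisfy the $\ell_2$-Dobrushin condition \cite{Mar} or spectral independence \cite{CLV}. Here we verify the other two assumptions for the Ising model
\[ \nu(x)\propto\exp\Big(\beta\sum_{i\sim j}x_ix_j+\sum_ig_ix_i\Big), \]
and so prove Corollary~\ref{cor:ising}.

\paragraph{The planar model for $\beta\le\beta_c$.} We use two known results.
\begin{itemize}
\item Ding, Song and Sun \cite[Theorem 1.1]{DSS}: in a finite ferromagnetic Ising model, for any field $g$, any field $h\ge0$ and any site $o$,
\[ \langle x_o\rangle_{g+h}-\langle x_o\rangle_{g-h}\le\langle x_o\rangle_h-\langle x_o\rangle_{-h}. \]
\item By the crossing estimates of Duminil-Copin, Hongler and Nolin \cite{DHN}, there is an absolute $c_0>0$ such that the critical FK-Ising model on the annulus $3Q\setminus Q$, with wired boundary conditions, has no open path between the two boundaries with probability at least $c_0$. By monotonicity the same holds for $\beta<\beta_c$.
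\end{itemize}
Let $Z(\zeta,\xi)$ be the partition function of $3Q\setminus Q$, with spins $\zeta$ on $Q$ and $\xi$ on $\partial(3Q)$. Put
\[ \Psi(\zeta,\xi)=\log\frac{Z(\zeta,\xi)Z(-,-)}{Z(\zeta,-)Z(-,\xi)},\qquad\Psi_g=\Psi(+,+). \]
If we let the spins $\zeta$ and $\xi$ take real values, the FKG inequality gives $\partial_{\zeta_i}\partial_{\xi_j}\log Z\ge0$. Hence $0\le\Psi(\zeta,\xi)\le\Psi_g$. As a function of $\zeta$, the probability $\nu_{3Q}^\xi(X_Q=\zeta)$ is proportional to $e^{\Psi(\zeta,\xi)}$ times a weight that does not depend on $\xi$. So changing $\xi$ changes it by a factor of at most $e^{2\Psi_g}$.

Now merge $Q$ into a single spin $o$ with field $t$. Under the boundary condition $\pm$, its mean is $\tanh(t+a_\pm)$, where $a_+-a_-=\Psi_g/2$. For $t=-(a_++a_-)/2$, the two means differ by $2\tanh(\Psi_g/4)$. With no fields they differ by $2\tanh(\Psi_0/4)$. The Ding--Song--Sun inequality therefore gives $\Psi_g\le\Psi_0$.

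At zero field, the random-cluster representation identifies $e^{-\Psi_0/2}=Z(+,-)/Z(+,+)$ with the wired probability that no open path crosses the annulus. Thus Assumption~\ref{a2} holds with $K=c_0^{-4}$.

\paragraph{Pure phases for $\beta\ne\beta_c$.} Let $\langle\cdot\rangle$ denote the zero-field plus state on $\mathbb Z^d$; the minus state is symmetric. Its truncated two-point function $\langle x_i;x_j\rangle$ decays exponentially for all $d\ge2$ and $\beta\ne\beta_c$. The last case of this was proved by Duminil-Copin, Goswami and Raoufi \cite{DGR}.

Add a field $t\ge0$ at the sites of $Q$ adjacent to $\partial Q$. At $t=4d\beta$, the resulting law on $Q$ stochastically dominates $\nu_Q^+$. By the GHS inequality \cite{GHS}, the magnetization is concave in $t$. So for $i\in Q^{(r)}$,
\[ \langle x_i\rangle_Q^+-\langle x_i\rangle\le4d\beta\sum_{j\in Q\text{ adjacent to }\partial Q}\langle x_i;x_j\rangle\le C|Q|e^{-cr}. \]
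By the monotone coupling, the laws of $X_{Q^{(r)}}$ under $\nu_Q^\xi$ and $\nu_Q^+$ are at total variation distance at most $\sum_{i\in Q^{(r)}}(\langle x_i\rangle_Q^+-\langle x_i\rangle_Q^\xi)$. The average of this sum over $\xi$ is at most $C|Q|^2e^{-cr}$. The triangle inequality gives Assumption~\ref{a3}.

\paragraph{Phase coexistence.} At zero field the planar model has a unique Gibbs state for $\beta\le\beta_c$. For $\beta>\beta_c$, every Gibbs state is a mixture of the plus and minus states \cite{Aiz,Hig}. So the two cases above cover all extremal states.

Consider a mixture with weights $p,1-p\in(0,1)$. By the ergodic theorem, the average spin in $\Lambda$ tends to $m^*>0$ in one phase and to $-m^*$ in the other. A coalition of size $o(n)$ therefore cannot force either outcome of the majority rule with probability above $\max(p,1-p)+o(1)$. This completes the proof of Corollary~\ref{cor:ising}.

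\end{document}
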